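\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\Cut}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tnorm}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dive}{div}

\title{Instance Optimal Conforming $hp$-Adaptive Finite Elements\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

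\begin{document}
\maketitle

\begin{abstract}
We construct an $hp$-adaptive finite element method for second-order elliptic problems on simplicial meshes in any dimension $d\ge 2$, and we prove that it is instance optimal among conforming discretizations. Given a tolerance $\eps$, it returns a Galerkin solution whose error, including data oscillation, is at most $\eps$. The number of unknowns is at most a constant multiple of the least number $N(\eps)$ with which any conforming bisection mesh and any distribution of degrees reach this accuracy. The constant is independent of the solution, the tolerance, and the degrees, and the work is polynomial in $N(\eps)$ and $\log(1/\eps)$. The main ingredient is an algorithm that minimizes an arbitrary positive integer element cost exactly over all conforming bisection meshes, by computing a maximum flow in a network that is built on demand.
\end{abstract}

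\section{Introduction}

Finite element estimates that are uniform in the polynomial degree usually rest on stable polynomial liftings. These operators go back to Babu\v{s}ka et al.\ \cite{BCMP,BS} on the triangle and to Mu\~noz-Sola \cite{MS} on the tetrahedron. Parker and S\"uli \cite{PS} constructed liftings on the tetrahedron for any number of normal derivatives and in $L^p$-based Sobolev spaces. Much of the interest in the resulting a priori and a posteriori theory \cite{BS,BPS,EV} comes from $hp$-adaptivity. A good choice of mesh and degrees gives exponential convergence even for singular solutions \cite{GB,FS}, and one would like an algorithm that provably finds such a choice from the data alone. For a fixed degree, adaptive methods are known to converge at optimal rates \cite{BDD,St07}, and some are instance optimal \cite{DKS}. For variable degree, there are strategies with guaranteed error reduction \cite{BD,DESV}, but error reduction does not control the number of unknowns.

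The closest earlier work is that of Canuto, Nochetto, Stevenson, and Verani \cite{CNSV}. Their method, analyzed in one and two dimensions, alternates an error reduction step with a coarsening step based on the near-best $hp$-tree algorithm of Binev \cite{Binev}. In two dimensions it leaves two problems open. (i) The tree algorithm produces partitions with arbitrarily many hanging nodes, and optimality refers to these partitions. The Galerkin problems are solved on their conforming refinements, which can be larger by an unbounded factor: restoring conformity next to a group of small linear elements cuts one element of high degree into many elements of high degree. Near-best algorithms on conforming meshes are available for a fixed degree \cite{BFV}, but they rely on subadditivity of the element errors, which is lost once a price is put on the degree. (ii) The analysis is not uniform in the degree. A logarithm of the largest degree is lost in passing from broken to conforming approximation, and the cost of error reduction is not bounded in proportion to the size of the space. There has been progress on (ii) \cite{CNSV2,DL,EV}. To our knowledge, (i) has remained open, and no instance optimal conforming $hp$-adaptive method is known in any dimension $d\ge2$.

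We give such a method for every $d\ge 2$; see Theorem~\ref{thm:main}. The new ingredient is Theorem~\ref{thm:flow}, which solves (i). We identify conforming bisection meshes with the cuts of a network, and we show that an exact minimum cut of this infinite network can be found after inspecting a number of simplices proportional to the optimal cost. No monotonicity or subadditivity of the cost is needed.

Several ideas are taken from earlier work. The outer loop is that of \cite{CNSV}. The order structure of conforming bisection meshes was exploited in \cite{DKS}, the reduction of closure problems to minimum cuts is due to Picard \cite{Picard}, and Lagrangian pruning of trees is classical \cite{CLG}. We also need two degree-robust estimates as tools. The first compares conforming and broken approximation; see \cite{Veeser} for fixed degree and \cite{EV} for degree-robust polynomial extensions when $d\le3$. The second is a saturation property, which was studied in \cite{CNSV2} and proved on triangular meshes by Ding and Li \cite{DL}. Since we can afford to multiply the degrees by a constant, both have short proofs in all dimensions, which we include. They combine the averaging operator behind the liftings in \cite{MS,PS} with the bubble transform of Falk and Winther \cite{FW}.

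Section~\ref{sec:setting} fixes the setting and ends with the main result. In Section~\ref{sec:construction} we assemble the algorithm from its components and prove the main result. The components are analyzed afterwards: Section~\ref{sec:flow} treats the optimization over conforming meshes, Section~\ref{sec:jumps} the lifting of polynomial jumps, and Section~\ref{sec:saturation} error reduction.

\section{Conforming $hp$-spaces and statement of the main result}
\label{sec:setting}

Let $\Omega\subset\mathbb{R}^d$, $d\ge2$, be a bounded Lipschitz domain with a conforming simplicial mesh $\T_0$. Let $A$ be a symmetric, uniformly positive definite matrix field whose entries are polynomials of degree at most $r$ on each element of $\T_0$. Given $f\in L^2(\Omega)$, we seek $u\in H^1_0(\Omega)$ such that
\begin{equation}\label{eq:pde}
 a(u,v):=\int_\Omega A\nabla u\cdot\nabla v=\int_\Omega fv\qquad\forall v\in H^1_0(\Omega).
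\end{equation}
We write $\|v\|_a^2:=a(v,v)$ and denote the $L^2(G)$ norm by $\|\cdot\|_G$. The space of polynomials of total degree at most $p$ is $\Pol_p$. Constants, including those hidden in $\lesssim$, $\approx$, and $O(\cdot)$, depend only on $\T_0$, the bisection rule, $A$, and $r$.

\subsection{Bisection meshes}

A bisection rule assigns a refinement edge to a simplex and splits the simplex into two children at the midpoint of that edge. The elements of $\T_0$ and all of their descendants form an infinite binary forest $\mathbb{F}$. We denote by $\mathbb{T}$ the family of all finite conforming meshes of $\Omega$ with elements in $\mathbb{F}$.

Suppose that an edge of $\T\in\mathbb{T}$ is the refinement edge of every element that contains it. We call the set of these elements a \emph{patch}. Bisecting all members of a patch gives another mesh in $\mathbb{T}$. We use two properties of the rule.
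\begin{enumerate}
\item[(B1)] The simplices in $\mathbb{F}$ are uniformly shape regular.
\item[(B2)] There is a routine $\textsc{Refine}(\M,K)$, for $K\in\M$, which performs finitely many patch bisections, the result being a mesh $\M'$ in which $K$ has been bisected. It needs $O(\#\M')$ operations. Any $j$ successive calls starting from $\T_0$ produce a mesh with at most $\#\T_0+C_0j$ elements.
\end{enumerate}
Both hold for newest vertex bisection and its standard generalization to higher dimensions when $\T_0$ is suitably labeled \cite{BDD,St08}. An initialization for arbitrary $\T_0$ is given in \cite{DGS}. By (B1), an element of $\T\in\mathbb{T}$ meets a bounded number of other elements, and their diameters are comparable to its own diameter $h_K$.

\subsection{The best $hp$-mesh}

An \emph{$hp$-mesh} is a pair $\D=(\T,p)$ consisting of a mesh $\T\in\mathbb{T}$ and arbitrary integers $p_K\ge1$, $K\in\T$. Set
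\[
 \Pol(\D):=\{v: v|_K\in\Pol_{p_K}\ \forall K\in\T\},\qquad
 V(\D):=\Pol(\D)\cap H^1_0(\Omega),\qquad \#\D:=\sum_{K\in\T}p_K^d .
\]
Thus $\dim V(\D)\le\dim\Pol(\D)\approx\#\D$. Let $u_\D\in V(\D)$ be the Galerkin solution of \eqref{eq:pde}. The data oscillation and the total error are
\[
 \osc(K,p):=\frac{h_K}{p}\min_{g\in\Pol_{p-1}}\|f-g\|_K,\qquad
 \osc(\D)^2:=\sum_{K\in\T}\osc(K,p_K)^2,
\]
\[
 \Err(\D)^2:=\|u-u_\D\|_a^2+\osc(\D)^2 .
\]
The benchmark for any adaptive method is
\[
 N(\eps):=\min\{\#\D:\ \D\text{ is an $hp$-mesh with }\Err(\D)\le\eps\},\qquad\eps>0 .
\]
This number is finite, as one sees by raising the degree on $\T_0$. No grading of the degrees is imposed on the competitors.

\subsection{Statement of the main result}

By an operation we mean an exact arithmetic operation, a comparison, a rounding, or the evaluation of $\int_Kf^2$ or $\int_Kfg$ for some $K\in\mathbb{F}$ and some monomial $g$.

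\begin{theorem}\label{thm:main}
There are an algorithm and constants $C$ and $\kappa$, with $\kappa$ depending only on $d$, such that the following holds. Given $f\in L^2(\Omega)$, a bound $\eps_0\ge\|u\|_a$, and a tolerance $0<\eps\le\eps_0$, the algorithm returns an $hp$-mesh $\D$ and the solution $u_\D$ with
\begin{equation}\label{eq:main}
 \Err(\D)\le\eps\qquad\text{and}\qquad \#\D\le C\,N(\eps).
\end{equation}
It solves at most $1+\log_2(\eps_0/\eps)$ Galerkin problems, each of dimension at most $CN(\eps)$, and it uses at most $CN(\eps)^\kappa\,(1+\log_2(\eps_0/\eps))$ operations in total.
\end{theorem}

The proof is in Section~\ref{sec:proof-main}. The same tolerance appears in both inequalities of \eqref{eq:main}, and nothing is assumed about the regularity of $u$. Every algebraic or exponential rate that conforming $hp$-meshes can attain is therefore attained by the algorithm. We record the exponential case.

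\begin{corollary}\label{cor:exp}
Suppose that $N(\eps)\le C_u(1+\log(\eps_0/\eps))^s$ for all $0<\eps\le\eps_0$, where $C_u,s>0$. Then the output satisfies
\[
 \|u-u_\D\|_a\le\eps_0\exp\bigl(1-\beta\,(\#\D)^{1/s}\bigr),\qquad \beta:=(CC_u)^{-1/s},
\]
and the number of operations is bounded by a polynomial in $\log(\eps_0/\eps)$.
\end{corollary}

The hypothesis holds with $s=3$ for Poisson's equation on a polygon with $f$ analytic on $\overline\Omega$; see \cite{BG,FS}.

\begin{remark}
The work bound is polynomial and is not claimed to be linear. The algorithm contains one integer parameter that must exceed a threshold depending on $\T_0$ and $A$; we do not compute this threshold or optimize $C$. The comparison is with isotropic meshes, so the theorem says nothing about anisotropic refinement towards the edges of a polyhedron.
\end{remark}

\section{Construction of the algorithm}
\label{sec:construction}

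Each pass of the algorithm raises all degrees, solves the discrete problem, and then replaces the $hp$-mesh by a near-best one for the computed solution. For $w\in H^1_0(\Omega)$ we use the element errors
\[
 e_w(K,p):=\min_{v\in\Pol_p}\|A^{1/2}\nabla(w-v)\|_K^2+\osc(K,p)^2,\qquad
 E_w(\D)^2:=\sum_{K\in\T}e_w(K,p_K).
\]
The definitions and the triangle inequality give
\begin{equation}\label{eq:lipschitz}
 E_u(\D)\le\Err(\D)\qquad\text{and}\qquad |E_w(\D)-E_{w'}(\D)|\le\|w-w'\|_a .
\end{equation}

\subsection{Enrichment}

Given $\D=(\T,p)$, define $\D^+:=(\T,p^+)$ by
\begin{equation}\label{eq:enrich}
 p_K^+:=2\max\{p_{K'}:K'\in\T,\ K'\cap K\neq\emptyset\}+2r+d,
\end{equation}
and let $\D^{+j}$ be the result of $j$ such enrichments. Since the number of neighbors is bounded,
\begin{equation}\label{eq:enrich-size}
 \#\D^+\le C_+\#\D .
\end{equation}
The first lemma shows that, after enrichment, the conforming error is controlled by the element errors.

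\begin{lemma}\label{lem:local}
There is a constant $C_L$ such that $\Err(\D^{+d})\le C_LE_u(\D)$ for every $hp$-mesh $\D$.
\end{lemma}

The proof is in Section~\ref{sec:proof-local}. The second lemma shows that enrichment reduces the error at a fixed rate.

\begin{lemma}\label{lem:reduce}
There is a constant $\vartheta\in(0,1)$ such that $\Err(\D^{+j})\le2\vartheta^j\Err(\D)$ for every $hp$-mesh $\D$ and every $j\ge0$.
\end{lemma}

The proof is in Section~\ref{sec:proof-reduce}.

\subsection{Coarsening}

The following result is the core of the paper. Its proof occupies Section~\ref{sec:flow}.

\begin{theorem}\label{thm:flow}
Let $c:\mathbb{F}\to\{1,2,\ldots\}$ be any function, and set
\[
 F(\T):=\sum_{K\in\T}c(K),\qquad F^*:=\min_{\T\in\mathbb{T}}F(\T).
\]
There is an algorithm which, given an integer $B\ge1$, returns a mesh $\T\in\mathbb{T}$ with $F(\T)=F^*$ if $F^*\le B$, and otherwise reports that $F^*>B$. It evaluates $c$ on $O(B)$ simplices and uses $O(B^2)$ further operations.
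\end{theorem}

We apply it to a cost that combines the size and the error of an element.

\begin{lemma}\label{lem:coarsen}
Let $w\in H^1_0(\Omega)$, $\delta>0$, and $n_*:=\min\{\#\D':E_w(\D')\le\delta\}$. There is a routine $\textsc{Coarsen}(w,\delta)$, which does not know $n_*$, that returns an $hp$-mesh $\D$ with
\[
 E_w(\D)\le\sqrt2\,\delta\qquad\text{and}\qquad\#\D\le4n_* .
\]
It evaluates $e_w(K,p)$ only on $O(n_*)$ simplices and for $p^d\le2n_*$. Apart from these evaluations, it uses $O(n_*^2)$ operations.
\end{lemma}

\begin{proof}
For $n=1,2,4,\ldots$, apply Theorem~\ref{thm:flow} with $B=2n$ and
\[
 c(K):=\min_{1\le p\le n^{1/d}}\Bigl(p^d+\bigl\lfloor n\,\delta^{-2}e_w(K,p)\bigr\rfloor\Bigr).
\]
Stop as soon as a mesh $\T$ is returned, and give each $K\in\T$ a degree $p_K$ that attains the minimum. Then $\#\D\le F(\T)\le2n$. Since $p_K^d\ge1$ compensates for the rounding, we also have $n\delta^{-2}E_w(\D)^2\le F(\T)\le2n$.

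Let $\D'=(\T',p')$ attain $n_*$. If $n\ge n_*$, then all degrees of $\D'$ are admissible in the definition of $c$, and so $F(\T')\le n_*+n\le2n$. The routine therefore stops with $n\le2n_*$. The counts follow by summing over the dyadic values of $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof-main}

Fix an integer $m\ge d$ with $16C_L\vartheta^{m-d}\le1$. Set $w_0:=0$ and $\eps_i:=2^{-i}\eps_0$. For $i=0,1,\ldots$, as long as $\eps_i\ge\eps$, compute
\[
 \widehat\D_i:=\textsc{Coarsen}(w_i,2\eps_i),\qquad
 \D_{i+1}:=\widehat\D_i^{\,+m},\qquad w_{i+1}:=u_{\D_{i+1}} .
\]
The output is the last $hp$-mesh $\D_{i+1}$ together with $w_{i+1}$.

\step{Step 1: Accuracy.} Suppose that $\|u-w_i\|_a\le\eps_i$, which is true for $i=0$. Lemma~\ref{lem:coarsen} and \eqref{eq:lipschitz} give $E_u(\widehat\D_i)\le(2\sqrt2+1)\eps_i\le4\eps_i$. By Lemmas~\ref{lem:local} and~\ref{lem:reduce},
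\[
 \|u-w_{i+1}\|_a\le\Err(\D_{i+1})\le2\vartheta^{m-d}\,\Err(\widehat\D_i^{\,+d})\le8C_L\vartheta^{m-d}\eps_i\le\eps_{i+1}.
\]
This closes the induction. In the last pass $\eps_{i+1}<\eps$.

\step{Step 2: Size.} Let $\D'$ attain $N(\eps_i)$. By \eqref{eq:lipschitz} and Step 1, $E_{w_i}(\D')\le2\eps_i$. Hence the number $n_*$ in the call of \textsc{Coarsen} is at most $N(\eps_i)\le N(\eps)$. Lemma~\ref{lem:coarsen} and \eqref{eq:enrich-size} give $\#\D_{i+1}\le4C_+^mN(\eps)$ in every pass.

\step{Step 3: Work.} There are at most $1+\log_2(\eps_0/\eps)$ passes. Each one assembles and solves a linear system of dimension $O(N(\eps))$ and calls \textsc{Coarsen} once. A simplex $K\in\mathbb{F}$ is either contained in an element of the mesh of $w_i$ or is a union of such elements. Evaluating $e_{w_i}(K,p)$ thus amounts to integrating polynomials over $O(N(\eps))$ simplices, computing moments of $f$, and solving two least squares problems. All polynomial spaces involved have dimension $O(N(\eps))$. Each of these tasks needs a number of operations that is polynomial in $N(\eps)$, with an exponent depending only on $d$. \qed

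\begin{remark}
If $f$ is a polynomial of degree at most $r$ on each element of $\T_0$, then $\osc(\D^+)=0$ for every $\D$. By \eqref{eq:enrich-size}, Theorem~\ref{thm:main} then also holds with $N(\eps)$ defined by the condition $\|u-u_\D\|_a\le\eps$ alone.
\end{remark}

\section{Optimal conforming meshes}
\label{sec:flow}

In this section we prove Theorem~\ref{thm:flow}. The algorithm keeps a mesh $\M$ that records the part of the forest explored so far.

\subsection{Meshes as cuts}

Let $\M$ be obtained from $\T_0$ by bisecting the patches $D_1,\ldots,D_J$, in this order. Let $\mathbb{F}(\M)$ consist of the elements of $\M$ and all of their ancestors. Each simplex of $\mathbb{F}(\M)\setminus\M$ belongs to exactly one patch.

We define a network whose nodes are a source $\mathsf{s}$, a sink $\mathsf{t}$, and the patches $D_1,\ldots,D_J$. It has one arc for each $K\in\mathbb{F}(\M)$:
\begin{itemize}
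\item the tail of $K$ is $\mathsf{s}$ if $K\in\T_0$, and otherwise it is the patch containing the parent of $K$;
\item the head of $K$ is $\mathsf{t}$ if $K\in\M$, and otherwise it is the patch containing $K$;
\item the capacity is $c_\M(K):=1$ if $K\in\M$, and otherwise $c_\M(K):=c(K)$.
\end{itemize}
A set $U$ of nodes is \emph{closed} if $\mathsf{s}\in U$, $\mathsf{t}\notin U$, and every arc with head in $U$ has its tail in $U$. We denote by $\T_U$ the set of arcs with tail in $U$ and head outside $U$.

\begin{lemma}\label{lem:cuts}
\begin{enumerate}
\item[(i)] If $U$ is closed, then $\T_U\in\mathbb{T}$.
\item[(ii)] For every $\T\in\mathbb{T}$ there is a closed set $U$ with $\sum_{K\in\T_U}c_\M(K)\le F(\T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Part (i).} Starting from $\T_0$, we bisect the patches in $U$ in their original order. We claim that each step is a patch bisection of the current mesh, so that conformity is preserved.

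Consider the step for $D_j\in U$, and let $K\in D_j$. Either $K\in\T_0$, or the parent of $K$ lies in an earlier patch, which belongs to $U$ because $U$ is closed. Since $K$ lies in no other patch, it is an element of the current mesh. The members of $D_j$ have a common refinement edge, and they cover a neighborhood in $\overline\Omega$ of its midpoint, because they did so when $\M$ was constructed. They are therefore all of the elements of the current mesh that contain this edge. This proves the claim.

The final mesh consists of the simplices that have been created but not bisected. These are the arcs in $\T_U$.

\step{Part (ii).} Call a simplex \emph{split} if it is a strict ancestor of an element of $\T$. Suppose that one member of a patch is split. Then the midpoint $z$ of the common refinement edge is a vertex of $\T$. If another member were not split, it would lie in an element $K'\in\T$. This element would contain the whole edge, so $z$ would be a point of $K'$ but not one of its vertices. This contradicts conformity. Hence either all members of a patch are split or none is.

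Let $U$ consist of $\mathsf{s}$ and the patches whose members are split. The parent of a split simplex is split, so $U$ is closed. Every $K\in\T_U$ is a union of elements of $\T$. If $K\notin\M$, then $K$ is not split, so $K\in\T$ and $c_\M(K)=c(K)$. If $K\in\M$, then $c_\M(K)=1$, which is at most the cost of any element of $\T$ contained in $K$. Summing over $K\in\T_U$ completes the proof.
\end{proof}

A \emph{flow} is an integer-valued function $\varphi$ on the arcs such that $\varphi(K)\le c_\M(K)$ for every arc, and such that inflow equals outflow at every patch. Negative values are allowed. The value of the flow is $|\varphi|:=\sum_{K\in\T_0}\varphi(K)$. No arc enters a closed set $U$, so adding the conservation laws over the patches in $U$ gives
\begin{equation}\label{eq:cut-value}
 |\varphi|=\sum_{K\in\T_U}\varphi(K).
\end{equation}
By Lemma~\ref{lem:cuts}(ii), every flow on every such network therefore satisfies
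\begin{equation}\label{eq:duality}
 |\varphi|\le F^* .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:flow}}

\step{Step 1: The algorithm.} We use augmenting paths \cite{FF} and enlarge the network only when none is available. An arc $K$ may be traversed forwards if $\varphi(K)<c_\M(K)$, and it may always be traversed backwards. Start with $\M=\T_0$ and $\varphi=0$. In each round, compute the set $U$ of nodes that can be reached from $\mathsf{s}$, and distinguish three cases.
\begin{enumerate}
\item[(a)] $\mathsf{t}\in U$. Choose a simple path from $\mathsf{s}$ to $\mathsf{t}$. Add $1$ to $\varphi$ on its forward arcs and subtract $1$ on its backward arcs. This gives a flow whose value is larger by $1$. If now $|\varphi|>B$, stop and report that $F^*>B$.
\item[(b)] $\mathsf{t}\notin U$, and $c(K)=1$ for all $K\in\T_U\cap\M$. Stop and return $\T_U$.
\item[(c)] $\mathsf{t}\notin U$, and some $K_*\in\T_U\cap\M$ has $c(K_*)\ge2$. Replace $\M$ by $\textsc{Refine}(\M,K_*)$. Keep $\varphi$ on the old arcs. Whenever a simplex is bisected during this call, give its value of $\varphi$ to its first child and the value $0$ to its second child.
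\end{enumerate}
In case (c), the new function is again a flow with the same value. Indeed, conservation holds at the old patches because their arcs keep their values, and it holds at the new patches member by member. The capacities of old arcs do not decrease. All values on new arcs are at most $1$, since they are zero or are inherited from an element of the old mesh $\M$.

\step{Step 2: Correctness.} A report in case (a) is correct by \eqref{eq:duality}. In case (b), the set $U$ is closed because backward steps are always allowed. Every arc in $\T_U$ is saturated, since otherwise its head would be reachable. Moreover, $c_\M=c$ on $\T_U$. By Lemma~\ref{lem:cuts}(i), \eqref{eq:cut-value}, and \eqref{eq:duality},
\[
 \T_U\in\mathbb{T}\qquad\text{and}\qquad F(\T_U)=|\varphi|\le\min\{F^*,B\}.
\]
Thus $\T_U$ is a minimizer and $F^*\le B$.

\step{Step 3: Every refinement is followed by an augmentation.} Consider the round after case (c). The tail of $K_*$ is still reachable, because the path that reached it avoided $\mathsf{t}$, and the arcs of that path are unchanged. The arc $K_*$ carries at most $1$ and now has capacity $c(K_*)\ge2$, so it can be traversed. The second child of $K_*$ and all of its descendants in $\mathbb{F}(\M)$ carry $0$, and their capacities are at least $1$. Following them down to an element of $\M$, we reach $\mathsf{t}$. Hence this round is of type (a).

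\step{Step 4: Cost.} There are at most $B+1$ rounds of type (a), and therefore at most $B+1$ rounds of type (c). By (B2), $\#\M\le\#\T_0+C_0(B+1)$ throughout. The network has at most $2\#\M=O(B)$ arcs, and $c$ is evaluated at most once on each of them. Each round needs $O(B)$ further operations. \qed

\section{Liftings of polynomial jumps}
\label{sec:jumps}

Fix an $hp$-mesh $\D=(\T,p)$. Let $H^1(\T)$ be the space of functions $y$ whose restrictions $y_K$ belong to $H^1(K)$. Gradients are taken elementwise, and we set
\[
 \tnorm{y}^2:=\sum_{K\in\T}\bigl(\|\nabla y\|_K^2+h_K^{-2}\|y\|_K^2\bigr).
\]
We show that polynomial jumps of $y$ can be lifted by a piecewise polynomial, and that the rest of $y$ splits into local pieces of a special form. The construction adapts the bubble transform \cite{FW} to broken functions. As in \cite{LZ}, the continuous part is obtained by averaging over a single element.

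\subsection{Local spaces}

We identify a subsimplex $\sigma$ of $\T$ with its set of vertices $\{x_i\}_{i\in\sigma}$, and we write $\omega_\sigma$ for the union of the elements containing it. Let $\lambda_i$ be the hat function of $x_i$, and set
\[
 \lambda_\sigma:=(\lambda_i)_{i\in\sigma},\qquad \rho_\sigma:=1-\sum_{i\in\sigma}\lambda_i,\qquad\rho_\emptyset:=1 .
\]
For $1\le n\le d$, define $\rho(\mu):=1-\sum_{i}\mu_i$ on $\mathbb{R}^n$ and $S_n:=\{\mu:\mu_i>0,\ \rho(\mu)>0\}$. For an integer $\gamma\ge0$, let $\|\cdot\|_\gamma$ be the norm of $L^2(S_n;\rho^\gamma d\mu)$. We denote by $X_{n,\gamma}$ the space of functions $\phi$ with $\|\phi\|_\gamma+\|\nabla\phi\|_\gamma<\infty$ and with zero trace on each face $\{\mu_i=0\}$.

Suppose that $\sigma$ has $n\le d$ vertices, and put $x(\mu,\xi):=\sum_{i\in\sigma}\mu_ix_i+\rho(\mu)\xi$. If $K\supset\sigma$ is an element and $\sigma^*$ is the face of $K$ opposite to $\sigma$, then
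\begin{equation}\label{eq:slices}
 \int_Kg=c_{d,n}|K|\int_{S_n}\fint_{\sigma^*}g(x(\mu,\xi))\,d\xi\;\rho(\mu)^{d-n}\,d\mu,
\end{equation}
and $\lambda_\sigma(x(\mu,\xi))=\mu$ for $\xi\in\sigma^*$. The gradients $\nabla\lambda_i$, $i\in\sigma$, are linearly independent on $K$, so shape regularity gives
\begin{equation}\label{eq:scaling}
 \|\nabla(\phi\circ\lambda_\sigma)\|_K^2\approx h_K^{d-2}\|\nabla\phi\|_{d-n}^2 .
\end{equation}

For $\sigma\not\subset\partial\Omega$ with $n\le d$ vertices, let $Z_\sigma$ consist of the functions that equal $\phi\circ\lambda_\sigma$ on $\omega_\sigma$, with $\phi\in X_{n,d-n}$, and vanish elsewhere. Such a function has zero trace on every facet that does not contain $\sigma$. Its two traces on a facet containing $\sigma$ agree, because its restrictions to the two adjacent elements correspond under the affine map that fixes the facet. Hence $Z_\sigma\subset H^1_0(\Omega)$. For an element $K$ we set $Z_K:=H^1_0(K)$, extended by zero.

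\begin{proposition}\label{prop:split}
Let $y\in H^1(\T)$ and $v\in\Pol(\D)$ satisfy $y-v\in H^1_0(\Omega)$. Then there are $\tilde v\in\Pol(\D^{+d})$ and $z_\sigma\in Z_\sigma$ such that
\[
 y=\tilde v+\sum_{\sigma\not\subset\partial\Omega}z_\sigma\qquad\text{and}\qquad
 \tnorm{\tilde v}^2+\sum_{\sigma\not\subset\partial\Omega}\tnorm{z_\sigma}^2\lesssim\tnorm{y}^2 .
\]
If $v=0$, then $\tilde v=0$.
\end{proposition}

\subsection{Averaging operators}

Let $\sigma$ have $n\le d$ vertices, and let $G\supset\sigma$ be an element or a facet. Choose a smooth function $\theta_G$ with compact support in the relative interior of $G$ and with $\int_G\theta_G=1$, by an affine change of variables from a fixed reference function. For $\mu\in\overline{S_n}$ with $\rho(\mu)>0$, define
\[
 G(\mu):=\{x(\mu,\xi):\xi\in G\},\qquad
 \Av_Gy(\mu):=\int_G\theta_G(\xi)\,y(x(\mu,\xi))\,d\xi .
\]
The set $G(\mu)\subset G$ is a copy of $G$ scaled by $\rho(\mu)$. When $G=\sigma$ is a facet, $\Av_G$ is the single-face lifting on which the construction in \cite{PS} is based. If $y\in\Pol_q$, then $\Av_Gy\in\Pol_q$, and $\Av_Gy(\mu)=y(\sum_i\mu_ix_i)$ when $\rho(\mu)=0$. We write $M$ for the Hardy--Littlewood maximal operator on $\mathbb{R}^d$, applied to extensions by zero.

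\begin{lemma}\label{lem:average}
Let $K\supset\sigma$ be an element, let $G$ be $K$ or a facet of $K$ containing $\sigma$, and let $y\in H^1(K)$. Set $\bar y_K(\mu):=\fint_{K(\mu)}y$. Then $\Av_Gy$ is smooth on $\overline{S_n}\cap\{\rho>0\}$, and there
\begin{equation}\label{eq:average}
 |\Av_Gy(\mu)-\bar y_K(\mu)|+\rho(\mu)\,|\nabla\Av_Gy(\mu)|\lesssim\rho(\mu)h_K\fint_{K(\mu)}|\nabla y| .
\end{equation}
In addition,
\begin{equation}\label{eq:decay}
 \|(y-\bar y_K\circ\lambda_\sigma)/\rho_\sigma\|_K\lesssim h_K\|\nabla y\|_K .
\end{equation}
\end{lemma}

\begin{proof}
A change of variables gives $\Av_Gy(\mu)=\int_Gk(\mu,x)y(x)\,dx$. The kernel $k(\mu,\cdot)$ is smooth in $\mu$, is supported in $G(\mu)$, has integral one, and satisfies $|k|+\rho|\nabla_\mu k|\lesssim|G(\mu)|^{-1}$. The left side of \eqref{eq:average} is therefore bounded by a multiple of $\fint_{G(\mu)}|y-\bar y_K(\mu)|$. The $W^{1,1}$ trace and Poincar\'e inequalities on $K(\mu)$ now give \eqref{eq:average}.

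A point $x\in K$ belongs to $K(\mu)$ for $\mu=\lambda_\sigma(x)$. For $y\in C^1(K)$, the potential estimate on convex sets \cite[Lemma 7.16]{GT} gives
\[
 |y(x)-\bar y_K(\mu)|\lesssim\int_{K(\mu)}\frac{|\nabla y(x')|}{|x-x'|^{d-1}}\,dx'\lesssim\rho_\sigma(x)\,h_K\,M(\nabla y)(x).
\]
The maximal theorem, density, and Fatou's lemma yield \eqref{eq:decay}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:split}}

For $1\le n\le d+1$, set
\[
 \mathcal{N}_n(y)^2:=\sum_{K\in\T}\Bigl(\|\nabla y\|_K^2+\sum_{\tau\subset K,\ |\tau|<n}h_K^{-2}\|y/\rho_\tau\|_K^2\Bigr),
\]
where $\tau$ ranges over sets of vertices of $K$, including the empty set. Thus $\mathcal{N}_1(y)=\tnorm{y}$. We modify $y$ and $v$ in stages $n=1,\ldots,d$. At the start of stage $n$, the following will hold:
\begin{enumerate}
\item[(H$_n$)] $y-v\in H^1_0(\Omega)$ and $\mathcal{N}_n(y)<\infty$. On each subsimplex with fewer than $n$ vertices, the polynomials $v_K$ of all elements containing it agree, and they vanish if the subsimplex lies in $\partial\Omega$.
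\end{enumerate}
The hypothesis of the proposition is (H$_1$). Assume (H$_n$), and fix a subsimplex $\sigma$ with $n$ vertices. Let $h$ be the diameter of $\omega_\sigma$.

\step{Step 1: Averaging along chains.} Suppose first that $\sigma\not\subset\partial\Omega$. Fix an element $K_0\supset\sigma$ and set $\chi:=\Av_{K_0}y_{K_0}$. Since $\Omega$ is Lipschitz, each element $K\supset\sigma$ is the end of a chain $K_0,K_1,\ldots,K_l=K$ of bounded length, in which consecutive elements share a facet $F_j=K_{j-1}\cap K_j$ containing $\sigma$.

If $\sigma\subset\partial\Omega$, we let $K_0$ stand for the exterior of $\Omega$, and we set $y_{K_0}=v_{K_0}=0$ and $\chi:=0$. The chain then starts with a boundary facet $F_1\supset\sigma$.

In both cases define
\[
 \pi_K:=\sum_{j=1}^l\Av_{F_j}(y_{K_j}-y_{K_{j-1}})=\sum_{j=1}^l\Av_{F_j}(v_{K_j}-v_{K_{j-1}}).
\]
The two sums are equal because $y-v\in H^1_0(\Omega)$. For $l\ge1$, rearranging the first sum gives
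\begin{equation}\label{eq:telescope}
 \chi+\pi_K=\Av_{F_l}y_K+\sum_{j=1}^{l-1}(\Av_{F_j}-\Av_{F_{j+1}})y_{K_j}+(\chi-\Av_{F_1}y_{K_0}).
\end{equation}

\step{Step 2: Pointwise bounds.} Define
\[
 g_\sigma:=|\nabla y|+\sum_{\tau\subsetneq\sigma}\frac{|y|}{h\rho_\tau}\quad\text{on }\omega_\sigma,\qquad\text{so that}\qquad
 \sum_{|\sigma|=n}\|Mg_\sigma\|_{\omega_\sigma}^2\lesssim\mathcal{N}_n(y)^2 .
\]
For $\tau\subseteq\sigma$, let $P_\tau\mu$ be obtained from $\mu$ by setting the coordinates outside $\tau$ to zero. Let $x$ be an interior point of an element containing $\sigma$, and put $\mu:=P_\tau\lambda_\sigma(x)$, so that $\rho(\mu)=\rho_\tau(x)$.

For each element $K'\supset\sigma$, the set $K'(\mu)$ has volume comparable to $(\rho(\mu)h)^d$ and lies within a distance $O(\rho(\mu)h)$ of $x$. Averages over it are therefore bounded by a multiple of the maximal function at $x$. Moreover, $\rho_\tau\le\rho(\mu)$ on $K'(\mu)$. Hence \eqref{eq:average} shows that, for $\psi=\chi$ and for $\psi=\pi_K$,
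\begin{equation}\label{eq:pointwise}
\begin{aligned}
 |\psi(\mu)|+|\nabla\psi(\mu)|&\lesssim h\,Mg_\sigma(x)&&\text{for all }\tau\subseteq\sigma,\\
 |\psi(\mu)|&\lesssim h\,\rho_\tau(x)\,Mg_\sigma(x)&&\text{if }\tau\neq\sigma .
\end{aligned}
\end{equation}
Each difference in \eqref{eq:telescope} compares two averages of $y$ taken from the same element. Applying \eqref{eq:average} to these differences and to the first term, and then using \eqref{eq:decay}, we obtain
\begin{equation}\label{eq:match}
 h^{-1}\bigl\|\bigl(y-(\chi+\pi_K)\circ\lambda_\sigma\bigr)/\rho_\sigma\bigr\|_K\lesssim\|Mg_\sigma\|_{\omega_\sigma}.
\end{equation}
For $l=0$, this follows directly from Lemma~\ref{lem:average}.

\step{Step 3: Cut-off.} We use the rational cut-off operator of \cite{FW},
\[
 \Cut\psi(\mu):=\sum_{\tau\subseteq\sigma}(-1)^{|\sigma\setminus\tau|}\frac{\rho(\mu)}{\rho(P_\tau\mu)}\,\psi(P_\tau\mu).
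\]
On the face $\mu_i=0$, the terms for $\tau$ and $\tau\cup\{i\}$ cancel, so $\Cut\psi=0$ there. The rational factor equals $1$ for $\tau=\sigma$. For $\tau\ne\sigma$ it lies in $[0,1]$, and its gradient is $O(1/\rho(P_\tau\mu))$. By \eqref{eq:pointwise}, for $\psi\in\{\chi,\pi_K\}$ we have
\begin{equation}\label{eq:cutoff}
 |\nabla(\Cut\psi\circ\lambda_\sigma)|+h^{-1}|\Cut\psi\circ\lambda_\sigma|
 +\frac{|(\Cut\psi-\psi)\circ\lambda_\sigma|}{h\rho_\sigma}\lesssim Mg_\sigma\qquad\text{a.e.\ in }\omega_\sigma .
\end{equation}
On each element $K\supset\sigma$ set
\[
 z_\sigma:=\Cut\chi\circ\lambda_\sigma,\qquad v_\sigma:=\Cut\pi_K\circ\lambda_\sigma,
\]
and extend both functions by zero. Then $z_\sigma\in Z_\sigma$ if $\sigma\not\subset\partial\Omega$, and $z_\sigma=0$ otherwise. By \eqref{eq:cutoff},
\begin{equation}\label{eq:stage}
 \sum_{|\sigma|=n}\bigl(\tnorm{z_\sigma}^2+\tnorm{v_\sigma}^2\bigr)\lesssim\mathcal{N}_n(y)^2 .
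\end{equation}

\step{Step 4: Polynomial preservation.} Let $q\ge1$ bound the degree of $v$ on $\omega_\sigma$. Then $\pi_K\in\Pol_q$, and
\[
 \pi_K(\mu)=(v_K-v_{K_0})\Bigl(\sum_i\mu_ix_i\Bigr)\qquad\text{when }\rho(\mu)=0 .
\]
If $\emptyset\ne\tau\subsetneq\sigma$, then (H$_n$) shows that $\pi_K(P_\tau\mu)$ vanishes where $\rho(P_\tau\mu)=0$. It is therefore divisible by $\rho(P_\tau\mu)$. The term for $\tau=\emptyset$ is a multiple of $\rho$. It follows that $\Cut\pi_K\in\Pol_q$ and that $\Cut\pi_K=\pi_K$ on $\{\rho=0\}$.

Thus $v_\sigma|_K\in\Pol_q$ equals $v_K-v_{K_0}$ on $\sigma$. It vanishes on every other subsimplex of $K$ with at most $n$ vertices, since such a subsimplex omits a vertex of $\sigma$. Consequently,
\[
 v':=v-\sum_{|\sigma|=n}v_\sigma\qquad\text{and}\qquad y':=y-\sum_{|\sigma|=n}(v_\sigma+z_\sigma)
\]
satisfy $y'-v'\in H^1_0(\Omega)$, and $v'$ has the property required in (H$_{n+1}$).

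\step{Step 5: The bound $\mathcal{N}_{n+1}(y')\lesssim\mathcal{N}_n(y)$.} The gradient of $y'$ is controlled by \eqref{eq:stage}. On an element $K\supset\sigma$, write $\psi:=\chi+\pi_K$ and
\[
 y'=(y-\psi\circ\lambda_\sigma)+(\psi-\Cut\psi)\circ\lambda_\sigma-\sum_{\sigma'\subset K,\ |\sigma'|=n,\ \sigma'\neq\sigma}(v_{\sigma'}+z_{\sigma'}).
\]
After division by $h\rho_\sigma$, the first two terms are bounded in $L^2(K)$ by \eqref{eq:match} and \eqref{eq:cutoff}. Each $\sigma'$ in the sum has a vertex $x_i\notin\sigma$. Then $\lambda_i\le\rho_\sigma$, and $v_{\sigma'}+z_{\sigma'}$ vanishes on the facet $\{\lambda_i=0\}$ of $K$. Hardy's inequality along lines parallel to an edge ending at $x_i$ gives
\[
 h^{-1}\|(v_{\sigma'}+z_{\sigma'})/\rho_\sigma\|_K\lesssim\|\nabla(v_{\sigma'}+z_{\sigma'})\|_K .
\]
Finally, a set $\tau$ of fewer than $n$ vertices of $K$ is contained in some $\sigma\subset K$ with $n$ vertices, and then $\rho_\tau\ge\rho_\sigma$. Summing these estimates proves the bound. Hence $(y',v')$ satisfies (H$_{n+1}$).

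\step{Step 6: Conclusion.} After stage $d$, the remaining function $y'$ satisfies $y'/\lambda_i\in L^2(K)$ for each vertex $x_i$ of each element $K$. Thus $z_K:=y'|_K\in H^1_0(K)$. Let $\tilde v$ be the sum of all the functions $v_\sigma$. The estimate follows from \eqref{eq:stage}, Step 5, and finite overlap.

In each of the $d$ stages, the degree on an element grows at most to the largest degree among the elements that meet it. Hence $\tilde v\in\Pol(\D^{+d})$. If $v=0$, then every $\pi_K$ vanishes, and so $\tilde v=0$. \qed

\subsection{Proof of Lemma~\ref{lem:local}}
\label{sec:proof-local}

Let $v_K\in\Pol_{p_K}$ attain the minimum in $e_u(K,p_K)$, with its additive constant chosen so that $\int_K(v_K-u)=0$. Poincar\'e's inequality shows that $y:=v-u$ satisfies $\tnorm{y}\lesssim E_u(\D)$, and $y-v=-u\in H^1_0(\Omega)$. Let $\tilde v$ be given by Proposition~\ref{prop:split}. Then
\[
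 v-\tilde v=u+(y-\tilde v)\in\Pol(\D^{+d})\cap H^1_0(\Omega)=V(\D^{+d}),
\]
and $\|u-(v-\tilde v)\|_a\lesssim\tnorm{y}+\tnorm{\tilde v}\lesssim E_u(\D)$. The lemma follows from the best approximation property of the Galerkin solution and from $\osc(\D^{+d})\le\osc(\D)\le E_u(\D)$. \qed

\section{Error reduction by enrichment}
\label{sec:saturation}

We construct a bounded operator from $H^1_0(\Omega)$ into $V(\D^+)$ that preserves all moments seen by the residual of $u_\D$. Proposition~\ref{prop:split} reduces this to a problem on $S_n$.

\subsection{A moment-preserving operator on the reference simplex}

We use the following localization estimate of Ivanov, Petrushev, and Xu \cite{IPX}. Write $\mu_0:=\rho(\mu)$, and fix $\alpha_0,\ldots,\alpha_n\ge0$. Let $Q_k(\mu,\nu)$ be the reproducing kernel of the space of orthogonal polynomials of exact degree $k$ on $S_n$ for the weight $\prod_{j=0}^n\mu_j^{\alpha_j}$. Fix a nonnegative function $\eta\in C^\infty[0,\infty)$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Then, for each $s>0$, the kernels $L_q:=\sum_k\eta(k/q)Q_k$, $q\ge1$, satisfy
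\begin{equation}\label{eq:ipx}
 |L_q(\mu,\nu)|\le\frac{C_s\,q^n}{(1+q\Delta)^{s}}\prod_{j=0}^n\bigl[(\mu_j+q^{-2})(\nu_j+q^{-2})\bigr]^{-\frac{\alpha_j}{2}-\frac14},
 \qquad \Delta^2:=\sum_{j=0}^n(\sqrt{\mu_j}-\sqrt{\nu_j})^2 .
\end{equation}
The constant $C_s$ is independent of $q$.

\begin{lemma}\label{lem:reference}
Let $1\le n\le d$, $0\le\gamma\le d$, $q\ge1$, and $b:=\mu_1\cdots\mu_n$. There is a linear map $\Pi_q:X_{n,\gamma}\to b\,\Pol_{2q}$ such that $\|\nabla\Pi_q\phi\|_\gamma\lesssim\|\nabla\phi\|_\gamma$ and
\begin{equation}\label{eq:moments}
 \int_{S_n}\partial_i(\phi-\Pi_q\phi)\,g\,\rho^\gamma=0\quad\forall g\in\Pol_q,\ 1\le i\le n,\qquad
 \int_{S_n}(\phi-\Pi_q\phi)\,g\,\rho^\gamma=0\quad\forall g\in\Pol_{q-1}.
\end{equation}
If $\gamma=0$ and $\phi$ vanishes on $\{\rho=0\}$, then so does $\Pi_q\phi$.
\end{lemma}

\begin{proof}
All integrals are over $S_n$ unless indicated otherwise. We first note that
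\begin{equation}\label{eq:ibp}
 \int W\cdot\nabla\phi=-\int\phi\,\dive W\qquad\forall\phi\in X_{n,\gamma}
\end{equation}
whenever $W$ is a polynomial vector field such that $\rho^\gamma$ divides $W$ and $\dive W$, and $\rho^{\gamma+1}$ divides $W\cdot\nabla\rho$. To see this, multiply $W$ by a smooth function of $\rho/t$ that vanishes for $\rho\le t$ and equals one for $\rho\ge2t$, and integrate by parts. The additional term is bounded by a multiple of $\int_{\{\rho<2t\}}|\phi|\rho^\gamma$, which tends to zero as $t\to0$.

\step{Step 1: Projections of the gradient.} Set $b_i:=b/\mu_i$. For $k\ge0$, define $G_i\in b_i\Pol_k$ by
\begin{equation}\label{eq:Gi}
 \int G_i\,g\,\rho^\gamma=\int\partial_i\phi\;g\,\rho^\gamma\qquad\forall g\in\Pol_k .
\end{equation}
This system is uniquely solvable because the weight $b_i\rho^\gamma$ is positive. We claim that $(G_1,\ldots,G_n)$ is a gradient.

Let $i\neq j$ and $\tilde g:=g\rho^{\gamma+1}$ with $g\in\Pol_k$. The function $G_i$ vanishes on $\{\mu_j=0\}$, the function $G_j$ vanishes on $\{\mu_i=0\}$, and the first derivatives of $\tilde g$ lie in $\rho^\gamma\Pol_k$. Integration by parts and \eqref{eq:Gi} give
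\[
 \int(\partial_jG_i-\partial_iG_j)\,\tilde g=-\int(G_i\,\partial_j\tilde g-G_j\,\partial_i\tilde g)
 =-\int(\partial_i\phi\,\partial_j\tilde g-\partial_j\phi\,\partial_i\tilde g).
\]
The field $W:=(\partial_j\tilde g)\mathbf{e}_i-(\partial_i\tilde g)\mathbf{e}_j$ is divergence free, and $W\cdot\nabla\rho=\rho^{\gamma+1}(\partial_ig-\partial_jg)$. The right side above therefore vanishes by \eqref{eq:ibp}. Since $\partial_jG_i-\partial_iG_j\in(b_i/\mu_j)\Pol_k$, we may take $g$ to be its polynomial factor, and we find that $\partial_jG_i=\partial_iG_j$.

Hence $G_i=\partial_i\phi_k$ for a unique polynomial $\phi_k$ of degree at most $n+k$ with $\phi_k(0)=0$. The tangential derivatives of $\phi_k$ vanish on each face $\{\mu_j=0\}$, so $\phi_k\in b\,\Pol_k$.

Suppose in addition that $\gamma=0$ and that $\phi=0$ on $\{\rho=0\}$. Taking $i=1$ and $g$ independent of $\mu_1$ in \eqref{eq:Gi}, we obtain $\int_{\{\rho=0\}}\phi_kg=0$. Every polynomial of degree at most $k$ on that face is the restriction of such a $g$. Choosing the restriction of $\phi_k/b$ shows that $\phi_k=0$ on $\{\rho=0\}$.

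\step{Step 2: Averaging over the degree.} Define
\[
 \Pi_q\phi:=\sum_{k=q}^{2q-1}\Bigl(\eta\bigl(\tfrac kq\bigr)-\eta\bigl(\tfrac{k+1}q\bigr)\Bigr)\phi_k .
\]
The coefficients sum to one. Step 1 thus gives the first identity in \eqref{eq:moments} and the last assertion of the lemma.

If $g\in\Pol_{q-1}$, integration in $\mu_1$ from the face $\{\rho=0\}$ shows that $g\rho^\gamma=\partial_1(g_1\rho^{\gamma+1})$ for some $g_1\in\Pol_{q-1}$. The second identity in \eqref{eq:moments} follows from the first and from \eqref{eq:ibp} with $W=g_1\rho^{\gamma+1}\mathbf{e}_1$.

\step{Step 3: Stability.} Fix $i$, and let $L_q$ be the kernel in \eqref{eq:ipx} for the weight $b_i\rho^\gamma$. By \eqref{eq:Gi} and summation by parts,
\[
 \partial_i\Pi_q\phi(\mu)=\int b_i(\mu)L_q(\mu,\nu)\,\partial_i\phi(\nu)\,\nu_0^\gamma\,d\nu .
\]
We have $\mu_j+q^{-2}\le2(\nu_j+q^{-2})(1+q\Delta)^2$, and the same bound holds with $\mu$ and $\nu$ exchanged. Since $s$ is arbitrary in \eqref{eq:ipx}, it follows that
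\[
 b_i(\mu)|L_q(\mu,\nu)|\lesssim\frac{q^n}{(1+q\Delta)^{n+1}}\,
 \min\Bigl\{\mu_0^{-\gamma}\prod_{j=0}^n\mu_j^{-1/2},\ \nu_0^{-\gamma}\prod_{j=0}^n\nu_j^{-1/2}\Bigr\}.
\]
Under the map $\nu\mapsto(\sqrt{\nu_0},\ldots,\sqrt{\nu_n})$, the measure $\prod_j\nu_j^{-1/2}d\nu$ becomes a multiple of surface measure on an orthant of the $n$-dimensional unit sphere, and $\Delta$ becomes Euclidean distance. The integrals of $b_i(\mu)|L_q(\mu,\nu)|$ against $\nu_0^\gamma d\nu$ and against $\mu_0^\gamma d\mu$ are therefore bounded uniformly in $q$ and in the remaining variable. Schur's test gives $\|\partial_i\Pi_q\phi\|_\gamma\lesssim\|\partial_i\phi\|_\gamma$.
\end{proof}

\subsection{The operator on a mesh}

\begin{lemma}\label{lem:fortin}
Let $\D=(\T,p)$ be an $hp$-mesh. For each $v\in H^1_0(\Omega)$ there is $\Pi v\in V(\D^+)$ such that $\|\nabla\Pi v\|_\Omega\lesssim\|\nabla v\|_\Omega$ and, for every $K\in\T$,
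\[
 \int_K\nabla(v-\Pi v)\cdot\mathbf{g}=0\quad\forall\mathbf{g}\in\Pol_{p_K+r}^{\,d},\qquad
 \int_K(v-\Pi v)\,g=0\quad\forall g\in\Pol_{p_K-1}.
\]
\end{lemma}

\begin{proof}
Let $v_1\in H^1_0(\Omega)$ be the piecewise linear Scott--Zhang interpolant \cite{SZ}, so that
\[
 \|\nabla v_1\|_\Omega+\tnorm{v-v_1}\lesssim\|\nabla v\|_\Omega .
\]
Proposition~\ref{prop:split}, applied to $v-v_1$ and the zero polynomial, gives $v=v_1+\sum_\sigma z_\sigma$ with $\sum_\sigma\tnorm{z_\sigma}^2\lesssim\|\nabla v\|_\Omega^2$.

Suppose that $\sigma$ has $n\le d$ vertices and that $z_\sigma=\phi\circ\lambda_\sigma$ on $\omega_\sigma$. Let $\hat z_\sigma\in Z_\sigma$ be given by $(\Pi_q\phi)\circ\lambda_\sigma$, where $\gamma=d-n$ and $q:=r+\max_{K\supset\sigma}p_K$. If $\sigma=K$ is an element, we use $d$ of its barycentric coordinates to identify $z_K$ with a function $\phi\in H^1_0(S_d)\subset X_{d,0}$, and we take $q:=r+p_K$. The last assertion of Lemma~\ref{lem:reference} then gives $\hat z_K\in H^1_0(K)$. In both cases $\hat z_\sigma$ has degree at most $2q+d$, so $\hat z_\sigma\in V(\D^+)$ by \eqref{eq:enrich}.

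Set $\Pi v:=v_1+\sum_\sigma\hat z_\sigma$. Stability follows from Lemma~\ref{lem:reference}, \eqref{eq:scaling}, and finite overlap. For a polynomial $g$, the inner average in \eqref{eq:slices} is a polynomial in $\mu$ of no larger degree. We apply this observation to $g$ and to $\mathbf{g}\cdot\nabla\lambda_i$. By \eqref{eq:moments}, each difference $z_\sigma-\hat z_\sigma$ then has the stated vanishing moments on every element.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduce}}
\label{sec:proof-reduce}

\step{Step 1: Saturation.} Let $v:=u-u_\D$ and $y:=v-\Pi v$. The components of $A\nabla u_\D$ lie in $\Pol_{p_K+r}$ on each $K$, so $a(u_\D,y)=0$ by Lemma~\ref{lem:fortin}. Since $\Pi v\in V(\D^+)$,
\[
 \|v\|_a^2=a(v,\Pi v)+a(v,y)=a(u_{\D^+}-u_\D,\Pi v)+\int_\Omega fy .
\]
On each element, $y$ is orthogonal to $\Pol_{p_K-1}$. The standard estimate
\[
 \min_{g\in\Pol_{p-1}}\|y-g\|_K\lesssim h_Kp^{-1}\|\nabla y\|_K
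\]
therefore gives $|\int_\Omega fy|\lesssim\osc(\D)\|\nabla y\|_\Omega$. By the stability of $\Pi$, there is a constant $C_1\ge2$ such that
\begin{equation}\label{eq:saturation}
 \|u-u_\D\|_a^2\le C_1\bigl(\|u_{\D^+}-u_\D\|_a^2+\osc(\D)^2\bigr).
\end{equation}

\step{Step 2: Contraction.} Set $\vartheta^2:=1-1/C_1\ge1/2$. Galerkin orthogonality and \eqref{eq:saturation} give
\[
 \|u-u_{\D^+}\|_a^2=\|u-u_\D\|_a^2-\|u_{\D^+}-u_\D\|_a^2\le\vartheta^2\|u-u_\D\|_a^2+\osc(\D)^2 .
\]
Since $p_K^+\ge2p_K$, we also have $\osc(\D^+)\le\frac12\osc(\D)$. The quantity $H(\D):=\|u-u_\D\|_a^2+4\osc(\D)^2$ thus satisfies
\[
 H(\D^+)\le\vartheta^2\|u-u_\D\|_a^2+2\osc(\D)^2\le\vartheta^2H(\D).
\]
Iterating this inequality and using $\Err(\D)^2\le H(\D)\le4\Err(\D)^2$ completes the proof. \qed

\end{document}
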